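\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
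\newcommand{\kk}{\mathbf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[A uniform Tits alternative]{A uniform Tits alternative for polynomial automorphisms in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14R10, 14E07, 14J50, 14E30, 20E05}
\keywords{Tits alternative, polynomial automorphism, Cremona group, free subgroup}

\begin{abstract}
By a theorem of Breuillard, the free subgroup in the Tits alternative for $\GL_n$ can be generated by words whose length depends only on $n$. We prove the same for the group $\Aut(\A^n)$ in characteristic zero, for every $n$ and regardless of the degrees of the generators. The result extends to smooth varieties of nonzero Euler characteristic. For the birational transformations of an arbitrary variety we establish the Tits alternative, with a uniform bound for all pairs that violate a fixed group law. In particular, a conjecture of Arzhantsev and Zaidenberg holds in characteristic zero.
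\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

All varieties in this paper are irreducible and defined over an algebraically closed field $\kk$ of characteristic zero. Two elements of a group form a \emph{free pair} if they freely generate a free group of rank two. A subset $S$ of a group is \emph{symmetric} if $1\in S=S^{-1}$. A group satisfies the \emph{Tits alternative} if each of its subgroups either contains a free pair or is virtually solvable. Tits~\cite{Tit72} proved this for $\GL_n(\kk)$, and Breuillard showed that the free pair can always be found among short words.

\begin{thm}[Breuillard~\cite{Bre08}]\label{thm:B}
For every $n$ there is an $N$ such that for any finite symmetric $S\subset\GL_n(\kk)$, either $\langle S\rangle$ is virtually solvable or $S^N$ contains a free pair.
\end{thm}

Among nonlinear transformation groups, the Tits alternative is known for $\Aut(\A^2)$~\cite{Lam01}, for birational groups of surfaces~\cite{Can11,Ure21}, and for the tame subgroup of $\Aut(\A^3)$~\cite{LP22}; see~\cite{Zha09} for automorphisms of projective varieties. Arzhantsev and Zaidenberg treated groups generated by finitely many $\Ga$-subgroups on an affine surface and conjectured that their result holds in all dimensions~\cite[Conjecture~0.3]{AZ23}. They also recorded the Tits alternative for $\Aut(\A^3_\CC)$ as an open question. The solvable side of their conjecture is understood thanks to~\cite{KZ24}; see also~\cite{CKRS26}.

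We show that Theorem~\ref{thm:B} remains true when linear maps are replaced by polynomial maps of arbitrary degrees. We write $\chi(X)$ for the Euler characteristic.

\begin{thm}\label{thm:main}
For every $n$ there is an $N=N(n)$ such that for any finite symmetric $S\subset\Aut(\A^n_\kk)$, either $\langle S\rangle$ is virtually solvable or $S^N$ contains a free pair.

The same holds in $\Aut(X)$ for any smooth variety $X$ with $\chi(X)\neq0$, with $N$ depending only on $X$. If $X$ is rationally connected then $N$ depends only on $\dim X$ and $\chi(X)$.
\end{thm}

The proof goes through the following theorem, which covers the Cremona groups of all ranks.

\begin{thm}\label{thm:bir}
For every variety $X$ there are integers $J,N$ and a nontrivial word $w$ in two letters with the following properties.
\begin{enumerate}
\item[(a)] A subgroup of $\Bir(X)$ without free pairs has a normal solvable subgroup whose index and derived length are at most $J$. Thus $\Bir(X)$ satisfies the Tits alternative.
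\item[(b)] If $f,g\in\Bir(X)$ and $w(f,g)\ne1$, then two words of length at most $N$ in $f^{\pm1},g^{\pm1}$ form a free pair.
\end{enumerate}
If $X$ is rationally connected then $J$, $N$ and $w$ depend only on $\dim X$.
\end{thm}

\begin{cor}\label{cor:AZ}
A group of automorphisms of an affine variety generated by finitely many $\Ga$-subgroups either contains a free pair or is a unipotent algebraic group.
\end{cor}

\begin{cor}\label{cor:amen}
For every $n$ there is a $c>0$ such that, whenever a finite symmetric $S\subset\Aut(\A^n_\kk)$ generates a group $\Gamma$ which is not virtually solvable, $|SA|\ge(1+c)|A|$ for all finite $A\subset\Gamma$.
\end{cor}

The proof has three parts. In Section~\ref{sec:cones} we let the group act on nef classes and use the Hodge index theorem to play ping-pong. If no short free pair turns up, then the commutators of a subgroup of bounded index almost fix a big nef class. In Section~\ref{sec:small} we show that a group which almost fixes such a class preserves a fibration or is linear, up to a linear quotient of bounded dimension. Theorem~\ref{thm:bir} follows in Section~\ref{sec:bir} by induction on the dimension. In Section~\ref{sec:aut} a $p$-adic argument removes the word $w$ in the case of automorphisms.

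Several ideas come from earlier work. The inequality behind our ping-pong lemma is modelled on Xie's recursive inequalities for a single map~\cite{Xie24}. The use of elements of minimal rank goes back to Tits, and that of stationary measures to Furstenberg~\cite{Fur63}. The induction in Lemma~\ref{lem:bounded} follows the pattern of Birkar's proof of boundedness for rationally connected Calabi--Yau pairs~\cite{Bir23}. The $p$-adic method is that of Bass and Lubotzky~\cite{BL83}, Bell~\cite{Bel06}, Poonen~\cite{Poo14}, and Cantat and Xie~\cite{CX18}.

Our constants are not effective, and we do not treat positive characteristic. We also leave open the following strengthening of Theorem~\ref{thm:bir}(b).

\begin{conj}
\emph{The first assertion of Theorem~\ref{thm:main} holds for $\Bir(\PP^n_\kk)$.}
\end{conj}

\section{Preliminaries}

\subsection{Virtually solvable groups and ultraproducts}
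Let $\cS_J$ be the class of groups having a normal solvable subgroup of index and derived length at most $J$. It is closed under subgroups, quotients and ultraproducts. Hence a group lies in $\cS_J$ as soon as all its finitely generated subgroups do. An extension of two groups of $\cS_J$ lies in $\cS_{J'}$, where $J'$ depends only on $J$. By the theorems of Mal'cev and Jordan, the virtually solvable subgroups of $\GL_m(\kk)$ lie in a class $\cS_{J(m)}$; see~\cite[Chapter~10]{Weh73}.

Thus Theorems~\ref{thm:main} and~\ref{thm:bir} are statements about finitely generated groups, and by the Lefschetz principle we may assume $\kk=\CC$.

Fix a nonprincipal ultrafilter $\omega$ on the natural numbers; ``almost all'' refers to $\omega$. Elements $a=(a_i)$ and $b=(b_i)$ of an ultraproduct $\prod_\omega G_i$ form an \emph{$\omega$-free pair} if $(a_i,b_i)$ is a free pair for almost all $i$. Such pairs lift along ultraproducts of homomorphisms.

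\begin{lem}\label{lem:linear}
A subgroup of $\prod_\omega\GL_m(\CC)$ without $\omega$-free pairs lies in $\cS_{J(m)}$.
\end{lem}

\begin{proof}
We may assume that it is generated by a finite symmetric set $S=(S_i)$. There are finitely many pairs of words of length $N$ in $S$, and none is $\omega$-free. By Theorem~\ref{thm:B}, almost all $\langle S_i\rangle$ are virtually solvable, so they lie in $\cS_{J(m)}$.
\end{proof}

\subsection{Nef classes}
A \emph{model} of $X$ is a normal projective variety with a birational map to $X$. Let $\mathbf N^1(X)$ be the direct limit under pullback of the spaces $N^1(W)_\RR$, where $W$ runs over the smooth models. The group $\Bir(X)$ acts on it and preserves the intersection form and the cones of nef, big and pseudoeffective classes. For classes $A,B$ we write $A\le B$ if $B-A$ is pseudoeffective. We use the following form of the Diskant inequality.

\begin{thm}[Boucksom--Favre--Jonsson~{\cite[Theorem~F]{BFJ09}}]\label{thm:Diskant}
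Let $n=\dim X\ge2$ and let $A,B$ be nef classes with $(A^n)=(B^n)=1$. Put $x=(A^{n-1}B)^{1/(n-1)}$. Then $\bigl(x-(x^n-1)^{1/n}\bigr)B\le A$.
\end{thm}

\subsection{Fibrations of Fano type}
By a \emph{pair} $(V,B+M)$ we mean a projective generalized pair with rational coefficients, with boundary $B\geq0$ and nef part $M$; see~\cite{Bir22}. We denote by $a(E;V,B+M)$ the log discrepancy of a divisor $E$ over $V$. Unless stated otherwise, the nef part is also big. It can then be replaced by an effective divisor, which turns an $\eps$-lc pair into an ordinary $\eps/2$-lc pair with big boundary and does not increase log discrepancies. So the results of~\cite{BCHM10} apply.

A pair of dimension $d$ is \emph{$r$-bounded} if there is a very ample $H$ with $H^d\le r$ and $(K_V+B+M)\cdot H^{d-1}\le r$. Degrees are measured with respect to $H$. By adjunction, the degree of $B+M$ is then bounded as well.

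\begin{thm}[Birkar]\label{thm:Birkar}
Given $d,\eps,r$, there are positive numbers $\delta=\delta(d,\eps)$, $r'$ and $c$ with the following properties. Let $(V,B+M)$ be an $\eps$-lc pair of dimension $d$. Let $f\colon V\to Y$ be a contraction, possibly birational or constant, such that $-K_V$ is big over $Y$ and $K_V+B+M\sim_\QQ f^*P$.
\begin{enumerate}
\item[(a)] The canonical bundle formula $P\sim_\QQ K_Y+D+M'$ defines a $\delta$-lc pair $(Y,D+M')$, whose nef part need not be big.
\item[(b)] If $Y$ has a very ample divisor $H$ with $H^{\dim Y}\le r$ and $P\cdot H^{\dim Y-1}\le r$, then $(V,B+M)$ is $r'$-bounded.
\item[(c)] If $(V,B+M)$ is $r$-bounded, $V$ is $\QQ$-factorial and $G\ge0$ has degree at most $r$, then $(V,B+cG+M)$ is $\eps/2$-lc.
\end{enumerate}
\end{thm}

Part (a) is~\cite[Theorem~1.1]{Bir23}, which is proved there for generalized pairs too. The canonical bundle formula in this setting is due to Filipazzi~\cite{Fil20}. The coefficient of a prime divisor in $D$ depends only on the crepant class of the pair over its generic point. The moduli part $M'$ depends only on the crepant class of the generic fibre.

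Parts (b) and (c) are~\cite[Theorems~2.2 and~2.3]{Bir22}. In (b) one adds half of a general member of $f^*|H|$ to the boundary in order to bound its degree, and in (c) one takes $f=\mathrm{id}$. The hypotheses in~\cite{Bir22} are that $mH-P$ be ample and $mH-G$ pseudoeffective for a bounded $m$. They follow from ours. Indeed, by a finite projection to projective space, an effective cycle of degree $e$ and codimension $j$ is part of an effective cycle of class $eH^j$. This handles $G$. It also shows that $eH-A$ is nef for each nef $A$ of degree $e$, and $A=P+(2d+1)H$ is nef by the cone theorem on $V$.

\begin{thm}[Jovinelly--Lehmann--Riedl]\label{thm:JLR}
A terminal Fano variety $F$ of dimension at most $n$ carries a family of curves $C\to F^{\mathrm{sm}}$ with $T_F|_C$ ample and $-K_F\cdot C\le c(n)$. Its members join two general points, and its general member avoids any given closed subset of codimension at least two.
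\end{thm}

These are the $1$-free curves of~\cite[Theorem~1.3 and \S2]{JLR25}. The bound $c(n)$ follows by Noetherian induction, since terminal Fano varieties are bounded~\cite{Bir21} and a $1$-free curve on a geometric generic fibre spreads out.

\section{Groups acting on Lorentzian cones}\label{sec:cones}

This section is devoted to the following proposition.

\begin{prop}\label{prop:cones}
Let $X_i$ be varieties of dimension $n\ge2$, and let $\Gamma\subset\prod_\omega\Bir(X_i)$ be a finitely generated group without $\omega$-free pairs. Then $\Gamma$ has a subgroup $\Gamma_1$ of index at most $n!$ with the following property. For every finite $T\subset[\Gamma_1,\Gamma_1]$ and every $\eps>0$, almost every $X_i$ carries a big nef class $L$ such that $t_iL\le(1+\eps)L$ for all $t\in T$.
\end{prop}

Different elements of $\Gamma$ may have degrees of incomparable sizes. We therefore work over an arbitrary real closed field $\KK$. We write $x\lesssim y$ if $x\le Cy$ for an integer $C$, and $x\asymp y$ if $x\lesssim y\lesssim x$.

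\subsection{Cones and flats}
The terminology is borrowed from~\cite{BH20}.

\begin{defi}
A \emph{Lorentzian cone of rank $n$} is a convex cone $\cE$ spanning a $\KK$-vector space with a nonzero symmetric $n$-linear form $(A_1\cdots A_n)$. We require the form to be nonnegative on $\cE$, and the bilinear form $(x\,y\,A_3\cdots A_n)$ to have at most one positive square for all $A_3,\dots,A_n\in\cE$. An element $A\in\cE$ is \emph{big} if $(A^n)>0$. We write $A\preceq B$ if $(AC_2\cdots C_n)\le(BC_2\cdots C_n)$ for all $C_j\in\cE$.

A \emph{similitude} is a linear automorphism $\gamma$ which preserves $\cE$ and multiplies the form by some $\mu(\gamma)>0$. It is an \emph{isometry} if $\mu(\gamma)=1$.
\end{defi}

The nef cone in $\mathbf N^1(X)$ is Lorentzian by the Hodge index theorem. Ultraproducts of Lorentzian cones of rank $n$ are Lorentzian.

If $Q$ is one of the bilinear forms above and $A,B,C\in\cE$, then
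\[Q(B,B)Q(A,C)\le2Q(A,B)Q(C,B).\]
This is the Cauchy--Schwarz inequality on the orthogonal complement of $B$. Iterating it gives the following inequality of Siu type; compare~\cite{Dan20}. For big $B$, for lists $\mathbf A,\mathbf C$ of elements of $\cE$ of lengths $a,c$ with $a+c\le n$, and for $\kappa=2^{n^2}$,
\begin{equation}\label{eq:Siu}
(B^n)(\mathbf A\,\mathbf C\,B^{n-a-c})\le\kappa\,(\mathbf A\,B^{n-a})(\mathbf C\,B^{n-c}).
\end{equation}
(To make all products positive during the iteration, add a small multiple of $B$ to each entry.) In particular,
\begin{equation}\label{eq:norm}
A\preceq\kappa|A|_B\,B,\qquad\text{where}\quad|A|_B=(AB^{n-1})/(B^n).
\end{equation}
For a similitude $\gamma$ put $\|\gamma\|_B=|\gamma B|_B$.

Fix a big $o$ with $(o^n)=1$. The \emph{rank} $\rk A$ is the largest $j$ with $(A^jo^{n-j})>0$. By~\eqref{eq:norm} it does not depend on $o$. A \emph{flat} is a subcone $\cF\subset\cE$ such that $A\preceq P\in\cF$ implies $A\in\cF$. Its rank is the largest rank of its elements.

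If $\rk(P+A)=\rk P$, then $|A|_{P+xo}$ stays bounded as $x\to0$, so $A\preceq cP$ for some $c\in\KK$ by~\eqref{eq:norm}. Hence a flat is determined by any of its elements of maximal rank. In particular, two distinct flats of rank $r$ meet in a flat of smaller rank. A product with more than $r$ factors from a flat of rank $r$ vanishes.

Let $\cO\subset\KK$ be a convex subring. Its residue field $\bar\KK$ is real closed, and we identify it with a maximal subfield of $\cO$. The set $\{A\in\cE:|A|_o\in\cO\}$, with the form reduced modulo the maximal ideal, is a Lorentzian cone $\bar\cE$ over $\bar\KK$. We call it the \emph{reduction} at $(\cO,o)$. By~\eqref{eq:norm},
\begin{equation}\label{eq:lift}
A\preceq P\text{ in }\bar\cE\quad\Longrightarrow\quad A\preceq2\kappa(P+\eta o)\text{ in }\cE\ \text{ for all positive }\eta\in\bar\KK.
\end{equation}

\subsection{Minimal displacement}

\begin{lem}\label{lem:hull}
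Let $T$ be a finite set of similitudes such that $tL\preceq L$ for some big $L$ and all $t\in T$. For $P\in\cE$ put $P_j=\sum_{|w|\le j}wP$, where $w$ runs over the words in $T$. Then $P_{n+1}\preceq CP_n$ for an integer $C$ depending only on $n$ and $|T|$.
\end{lem}

\begin{proof}
It suffices to find some integer $C$, since uniformity then follows by taking an ultraproduct of counterexamples. Put $v_j(x)=((P_j+xL)^n)$. We show that $v_{n+1}(x)\lesssim v_n(x)$ uniformly in $x>0$. This gives $P_{n+1}\preceq C(P_n+xL)$ by~\eqref{eq:norm}, and we let $x$ tend to $0$.

Suppose that $v_{n+1}(x)\lesssim v_n(x)$ for a given $x$, and put $B=P_n+xL$. Then $tB\preceq P_{n+1}+xL\preceq C'B$ for an integer $C'$. Rescale the form so that $(B^n)=1$, and reduce at $B$ and the convex hull of $\ZZ$. Let $r_j$ be the rank of $P_j$ in the reduction.

If $r_j=r_{j+1}$, then by~\eqref{eq:lift} we have $P_{j+1}\preceq c(P_j+\eta B)$ for all rational $\eta>0$, with an integer $c$ independent of $\eta$. Applying the elements of $T$ and summing, we get $r_{j+1}=r_{j+2}$. Since $0\le r_0\le r_1\le\dots\le n$, it follows that $r_n=r_{n+1}$. Now for $j=n,n+1$, the number $n-r_j$ is the lowest degree of a monomial of $v_j$ whose value at $x$ is comparable to $v_j(x)$.

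Cut $\KK_{>0}$ into finitely many intervals on each of which both $v_n$ and $v_{n+1}$ have a fixed largest monomial. On the unbounded interval both are $(L^n)x^n$. Assume $v_{n+1}\lesssim v_n$ at the upper end of an interval. If the two ends are comparable, this persists on the interval. If they are not, the two largest monomials have the same degree by the preceding paragraph, and it persists again. Descending through the intervals proves the claim.
\end{proof}

For a finite set $T$ of similitudes put $o(\lambda)=\sum_{|w|\le n}\lambda^{-|w|}wo$ and
\[\delta(T)=\inf_{\lambda>0}\ \max_{t\in T}\|t\|_{o(\lambda)}.\]
The infimum exists in $\KK$ because the function is semialgebraic. Apply Lemma~\ref{lem:hull} to the maps $t/\lambda$ with $\lambda=\kappa\max_t\|t\|_L$. We find that $\delta(T)\lesssim\max_t\|t\|_L$ for \emph{every} big $L$, and that a value comparable to $\delta(T)$ is attained at some $o(\lambda)$ with $\lambda\asymp\delta(T)$. The constants depend only on $n$ and $|T|$. Up to such constants, $\delta(T)$ is therefore independent of $o$ and invariant under conjugation.

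\begin{lem}\label{lem:blocks}
Let a group $\Gamma$ of similitudes preserve a flat $\cF$ of rank $r$, where $0<r<n$, and let $P\in\cF$ have rank $r$. Let $\cE'$ be $\cF$ with the form $(A_1\cdots A_r\,o^{n-r})$, and let $\cE''$ be $\cE$ with the form $(P^rB_1\cdots B_{n-r})$.
\begin{enumerate}
\item[(a)] $\Gamma$ acts on the Lorentzian cones $\cE'$ and $\cE''$ by similitudes, and $\mu=\mu'\mu''$.
\item[(b)] For big $A\in\cE'$, big $B\in\cE''$ and finite $T\subset\Gamma$, there is a big $L\in\cE$ with $\|t\|_L\le2\max(\|t\|'_A,\|t\|''_B)$ for all $t\in T$.
\item[(c)] $\delta(T)\asymp\max(\delta'(T),\delta''(T))$, with constants depending only on $n$ and $|T|$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $A_2,\dots,A_r\in\cF$ and $B_2,\dots,B_{n-r}\in\cE$. The flat $\cF$ is totally isotropic for the resulting bilinear form $Q$. As $Q$ has at most one positive square, the linear forms $Q(A,\cdot)$ with $A\in\cF$ are proportional. Changing one factor at a time, we obtain
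\[(\mathbf A\,\mathbf B)(P^ro^{n-r})=(\mathbf A\,o^{n-r})(P^r\,\mathbf B)\]
for lists $\mathbf A$ in $\cF$ and $\mathbf B$ in $\cE$ of lengths $r$ and $n-r$. We first obtain this when the $A_j$ have rank $r$ and the $B_j$ are big, so that all products are positive, and then in general by continuity. Part (a) follows.

As $x\to0$, the same identity shows that $\|t\|_{A+xB}$ tends to $\frac rn\|t\|'_A+\frac{n-r}n\|t\|''_B$. This gives (b) and one half of (c). Conversely, suppose $tL\preceq\lambda L$ for all $t\in T$. Then $\|t\|''_L\le\lambda$. Moreover, Lemma~\ref{lem:hull} for the maps $t/\lambda$ yields $P_n\in\cF$ of rank $r$ with $\|t\|'_{P_n}\le C\lambda$.
\end{proof}

\subsection{Ping-pong}
For an isometry $g$ put $d_j(g)=((go)^jo^{n-j})$ and $\sigma_j=d_j/d_{j-1}$, and write $\|g\|=\|g\|_o=\sigma_1(g)$. The Lorentzian property gives $\sigma_1\ge\dots\ge\sigma_n$. Since $d_0=d_n=1$, we have $d_j\ge1$. Moreover $d_j(g^{-1})=d_{n-j}(g)$, and $d_j(gh)\le\kappa d_j(g)d_j(h)$ by~\eqref{eq:Siu}.

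\begin{lem}\label{lem:pingpong}
Let $0<k<n$, let $\theta,\Delta\ge1$, and put $G=2^n\kappa^2\theta\Delta$. Let $(g_i)_{i\in\ZZ}$ be an $m$-periodic sequence of isometries such that for all $i$
\[d_k(g_ig_{i+1})\ge d_k(g_i)d_k(g_{i+1})/\theta\qquad\text{and}\qquad\sigma_k(g_i)/\sigma_{k+1}(g_i)\ge G^2.\]
Then $w=g_1\cdots g_m$ satisfies $\|w^j\|\,\|w^{-j}\|\ge\Delta^{2jm}$ for all $j\ge1$.
\end{lem}

\begin{proof}
Put $h_i=(\sigma_k(g_i)\sigma_{k+1}(g_i))^{-1/2}g_i$. Fix $i$ and put $A=h_i^{-1}o$ and $C=h_{i+1}o$. The numbers $c_j=(C^jo^{n-j})$ increase by a factor of at least $G$ at each step up to $j=k$, and afterwards decrease by such a factor. The numbers $a_j=(A^jo^{n-j})$ behave in the same way, with maximum at $j=n-k$.

By hypothesis, $((A+C)^n)\ge(A^{n-k}C^k)\ge a_{n-k}c_k/\theta$. On the other hand, for $j+l=n-1$ inequality~\eqref{eq:Siu} gives $(oA^jC^l)\le\kappa a_jc_l\le\kappa a_{n-k}c_k/G$. Thus $|o|_{A+C}\le2^{n-1}\kappa\theta/G$, and $2\Delta o\preceq A+C$ by~\eqref{eq:norm}.

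Let $L_0=o$, and for $i>0$ let $L_i=h_1\cdots h_io$ and $L_{-i}=h_0^{-1}\cdots h_{1-i}^{-1}o$. We have shown that $2\Delta L_i\preceq L_{i-1}+L_{i+1}$ for all $i$. Hence the numbers $x_i=|L_i|_o$ satisfy $2\Delta x_i\le x_{i-1}+x_{i+1}$, with $x_0=1$ and $x_{\pm1}\ge G\geq\Delta$. By induction $x_i\ge\Delta^{|i|}$. Finally, $x_{jm}x_{-jm}=\|w^j\|\,\|w^{-j}\|$.
\end{proof}

\subsection{The alternative for Lorentzian cones}

\begin{defi}
Two isometries $a,b$ form a \emph{Schottky pair} if there is an integer $C$ such that every cyclically reduced word $w$ in $a,b$ satisfies
\[\delta(\{w^{\pm1}\})\ge\Delta^{|w|/C-C},\qquad\text{where}\quad\Delta=2\delta(\{a^{\pm1},b^{\pm1}\}).\]

A finite set $T$ of similitudes is \emph{neutral} if for every rational $\eps>0$ and all large $m$ there is a big $L$ with $\|w\|_L\le(1+\eps)^m$ for all words $w$ in $T$ of length at most $m$.

A group $\Gamma$ acting by similitudes is \emph{triangular} if there are an ordered field $\Omega\supset\KK$ and homomorphisms $\chi_1,\dots,\chi_n\colon\Gamma\to\Omega_{>0}$ with product $\mu$ such that
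\begin{enumerate}
\item[(i)] $\delta(\{\gamma\})\asymp\max_j\chi_j(\gamma)$, uniformly in $\gamma\in\Gamma$;
\item[(ii)] every finite set on which all the $\chi_j$ are infinitesimally close to $1$ is neutral.
\end{enumerate}
\end{defi}

A Schottky pair generates a free group. Any two noncommuting elements of that group form a Schottky pair again, because finitely generated subgroups of a free group are undistorted.

\begin{lem}\label{lem:alt}
A finitely generated group $\Gamma$ acting on a Lorentzian cone by similitudes either contains a Schottky pair or has a triangular subgroup of finite index.
\end{lem}

\begin{proof}
We use induction on the rank $n$. Dividing the action by $\mu^{1/n}$ preserves triangularity and does not change the action of commutators. So we may assume that $\Gamma$ acts by isometries. Let $S$ be a finite symmetric generating set. Choose $o$ so that $\Delta=2\max_{s\in S}\|s\|$ is comparable to $\delta(S)$.

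\emph{Step 1: bounded orbits.} Suppose that $\|\gamma\|\le\Delta^m$ for some $m$ and all $\gamma\in\Gamma$. Then $L=\sum_{|w|\le2m}\Delta^{-|w|/2}wo$ satisfies $\|s\|_L\lesssim\sqrt\Delta$ for $s\in S$. Hence $\Delta\lesssim1$, the numbers $\|\gamma\|$ are bounded by an integer, and $\Gamma$ is triangular with all $\chi_j=1$. This covers the case $n=1$.

Otherwise, pass to ultrapowers $\Gamma^*,\cE^*,\KK^*$. Let $\cO$ be the convex hull of $\ZZ[\Delta]$ in $\KK^*$, and let $\bar\cE$ be the reduction of $\cE^*$ at $(\cO,o)$. The group $\Gamma$ acts on $\bar\cE$ by isometries. Call $u\in\Gamma^*$ \emph{large} if $\|u\|\notin\cO$. Large elements exist, and their inverses are large.

\emph{Step 2: an invariant flat.} Suppose that a subgroup of finite index preserves a flat of $\bar\cE$ of rank $r$, where $0<r<n$. The value of $\delta(T)$ is the same for $\cE$ and $\bar\cE$, up to constants depending on $n$ and $|T|$. Indeed, big elements of $\bar\cE$ are big in $\cE^*$, and the almost optimal elements $o(\lambda)$ are big in $\bar\cE$. Likewise, by \L o\'s's theorem, a set which is neutral for $\bar\cE$ is neutral for $\cE$. Since ordered fields can be amalgamated, it suffices to prove the lemma for $\bar\cE$.

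Apply the induction hypothesis to the cones $\cE',\cE''$ of Lemma~\ref{lem:blocks}. If both actions are virtually triangular, so is the action on $\bar\cE$, by that lemma. Suppose there is a Schottky pair for one of them, say $\cE'$. Apply the induction hypothesis to the action on $\cE''$ of the free group it generates. We find noncommuting $a,b$ in that group which either form a Schottky pair for $\cE''$ or lie in the derived subgroup of a triangular group. In the second case $\delta''(\{a^{\pm1},b^{\pm1}\})\lesssim1$. In both cases $a,b$ form a Schottky pair for $\cE'$, and hence for $\bar\cE$ by Lemma~\ref{lem:blocks}(c).

\emph{Step 3: general position.} From now on, no flat of $\bar\cE$ of rank $0<r<n$ has a finite orbit. We claim that for finitely many given large elements there is an $x\in\Gamma$ such that, for any two of them $u,v$,
\begin{equation}\label{eq:general}
\|ux^{\pm1}v\|\big/(\|u\|\,\|v\|)\in\cO^\times.
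\end{equation}
Let $\cF_u$ consist of those $A\in\bar\cE$ for which $|uA|_o/\|u\|$ is not a unit of $\cO$. It is a flat by~\eqref{eq:lift}, and it does not contain $o$. Condition~\eqref{eq:general} says that $x^{\pm1}A\notin\cF_u$ for the element $A=vo/\|v\|$, which has positive rank.

Let $\mathfrak m$ be an ultralimit of the Ces\`aro averages of the laws of the simple random walk on $(\Gamma,S)$. It is a finitely additive probability on $\Gamma$, stationary and invariant under inversion. So it suffices to show that $\nu(\cF)=\mathfrak m\{x:xA\in\cF\}$ vanishes for all proper flats $\cF$.

If not, consider the flats of least rank with $\nu>0$. This rank is positive, and their pairwise intersections are $\nu$-null. Hence $\nu$ attains a maximum on them, at finitely many flats. By stationarity, $\nu(\cF)$ is the mean of the $\nu(s\cF)$ over $s\in S$, so this finite set of flats is invariant. This contradiction proves the claim.

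\emph{Step 4: a Schottky pair.} For large $u$, let $k(u)$ be the largest $j$ with $d_j(u)/\|u\|^j\in\cO^\times$. Then $0<k(u)<n$, and $\sigma_{k(u)}(u)/\sigma_{k(u)+1}(u)\notin\cO$. Choose $u$ for which $k=k(u)$ is minimal. If~\eqref{eq:general} holds and one of the two large factors has invariant $k$, then so does the product, by the submultiplicativity of $d_{k+1}$.

We use Step 3 three times. First choose $x$ so that $h=uxu^{-1}$ and $h^{-1}$ are large with invariant $k$. Then choose $y$ in general position for $h^{\pm1}$, and put $a=hy$. Finally choose $z$ in general position for $a^{\pm1}$, and put $b=zaz^{-1}$. For $s,t\in\{a^{\pm1},b^{\pm1}\}$ with $t\ne s^{-1}$, the quotient $d_k(st)/(d_k(s)d_k(t))$ is now a unit of $\cO$. So the inequalities of Lemma~\ref{lem:pingpong} hold for these letters, with $\theta$ a power of $\Delta$. By \L o\'s's theorem they hold for some $a,b\in\Gamma$.

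Let $w$ be a cyclically reduced word in these $a,b$, and put $\lambda=\delta(\{w^{\pm1}\})$. A value comparable to $\lambda$ is attained at an element lying between $\Delta^{-c}o$ and $\Delta^co$, for some integer $c=c(w)$. Hence $\|w^{\pm j}\|\le\Delta^{2c}(C\lambda)^j$, with $C$ independent of $w$. Lemma~\ref{lem:pingpong} with $j$ large gives $C\lambda\ge\Delta^{|w|-1}$. As $\|a^{\pm1}\|$ and $\|b^{\pm1}\|$ are bounded by a power of $\Delta$, the pair $a,b$ is Schottky.
\end{proof}

The index in Lemma~\ref{lem:alt} is not bounded. The next lemma makes up for this.

\begin{lem}\label{lem:index}
Let a finitely generated group $\Gamma$ act by isometries and have a triangular subgroup of finite index. Then $\Gamma$ has a subgroup $\Gamma_1$ of index at most $n!$ such that all finite subsets of $[\Gamma_1,\Gamma_1]$ are neutral.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be triangular, normal and of finite index. Regard the $\chi_j$ as taking values in the ordered group $\Omega_{>0}$ modulo elements infinitesimally close to $1$, and put $\rho=\max_j\chi_j$. Property (i), applied to powers, shows that $\rho$ is invariant under conjugation by $\Gamma$. Since $\prod\chi_j=1$, the set $\Lambda=\{\rho=1\}$ is the common kernel of the $\chi_j$. So $\Lambda$ is normal in $\Gamma$, and the finite group $\Gamma/\Gamma_0$ acts on the lattice $A_0=\Gamma_0/\Lambda$, preserving $\rho$.

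Let $A\ne0$ be an invariant sublattice. Call a character of $A$ \emph{essential} if it agrees with $\rho$ on a set which is not covered by finitely many subgroups of infinite index. Some $\chi_j|_A$ is essential. Every essential character is nontrivial and equals one of the $\chi_j|_A$, and $\Gamma$ permutes the essential characters. Starting from $A_0$, let $A_{l+1}$ be the common kernel of the essential characters of $A_l$. Each $\chi_j$ is essential on at most one $A_l$. So the chain reaches $0$, and at most $n$ essential characters occur in all.

The subgroup $\Gamma_1$ fixing all of them has index at most $n!$. It acts on $A_0$ unipotently and through a finite group, hence trivially. By Schur's theorem, $\Gamma_1/\Lambda$ has finite derived subgroup.

Let $T\subset[\Gamma_1,\Gamma_1]$ be finite, and let $Q$ represent the finitely many cosets of $\Lambda\cap\langle T\rangle$ in $\langle T\rangle$. For $t\in T$ and $q\in Q$ write $tq=q't'$ with $q'\in Q$ and $t'\in\Lambda$. The elements $t'$ form a neutral set. If $L$ witnesses this for words of length at most $m$, then $\sum_{q\in Q}qL$ does so for $T$, up to the factor $\kappa$.
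\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cones}]
The group $\Gamma$ acts by isometries on the ultraproduct of the nef cones of the $X_i$. We first show that it has no Schottky pair.

Suppose $a,b$ is one, and choose $o$ with $\|a^{\pm1}\|,\|b^{\pm1}\|\le\Delta$. For $w\in\langle a,b\rangle$, let $f_j(w)$ be the standard part of $\log d_j(w)/\log\Delta$. This function is subadditive up to a constant and concave in $j$. Let $W$ be the position after $m$ steps of the simple random walk on the free group $\langle a,b\rangle$. By Kingman's theorem, $f_j(W)/m$ converges in probability to a constant $\ell_j$. The cyclically reduced length of $W$ grows linearly, and $W^{-1}$ has the same law as $W$. So the Schottky property gives $\ell_1>0$. Since $\ell_0=\ell_n=0$, there is a $k$ with $c=2\ell_k-\ell_{k-1}-\ell_{k+1}>0$.

Take four independent copies $W_1,\dots,W_4$ of $W$. For $\alpha\ne\beta$, each product $W_\alpha^{\pm1}W_\beta^{\pm1}$ has the law of the walk after $2m$ steps. Thus, for large $m$ and with positive probability, all eight letters $W_\alpha^{\pm1}$ have $\sigma_k/\sigma_{k+1}\ge\Delta^{cm/2}$, and all these products satisfy the first inequality of Lemma~\ref{lem:pingpong} with $\theta=\Delta^{cm/10}$. These finitely many inequalities then hold on almost every $X_i$. In a cyclically reduced word in $W_1W_2$ and $W_3W_4$, cyclically adjacent letters have different indices. By Lemma~\ref{lem:pingpong}, applied on $X_i$ with $2$ in place of $\Delta$, no such word is trivial. So $(W_1W_2,W_3W_4)$ is an $\omega$-free pair, contrary to the hypothesis.

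Lemmas~\ref{lem:alt} and~\ref{lem:index} now provide $\Gamma_1$. Let $T\subset[\Gamma_1,\Gamma_1]$ be finite and let $\lambda>1$ be real. By neutrality there is an $m$ such that almost every $X_i$ carries a big nef $L$ with $wL\preceq\lambda^mL$ for all words $w$ of length at most $m$. We drop the index $i$ and consider
\[\mathcal K=\{A\text{ nef}:\ wA\preceq\lambda^{|w|}L\ \text{ for all words $w$ in $T$ with }|w|<m\}.\]
This set is convex and contains $\lambda^{-m}L$. Its elements have bounded volume, and $t\mathcal K\subset\lambda\mathcal K$ for $t\in T$.

Choose $A\in\mathcal K$ whose volume is within a factor $\lambda$ of the supremum. As $(A+tA)/(2\lambda)\in\mathcal K$, we have $((A+tA)^n)\le2^n\lambda^{n+1}(A^n)$. Every mixed product of $A$ and $tA$ is at least $(A^n)$. Hence $(A^{n-1}\cdot tA)/(A^n)\le1+2^n(\lambda^{n+1}-1)$. For $\lambda$ close enough to $1$, Theorem~\ref{thm:Diskant} gives $tA\le(1+\eps)A$.
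\end{proof}

\section{The case of small displacement}\label{sec:small}

By a \emph{fibration} of $X$ we mean a dominant rational map $X\dashrightarrow Y$ with $0<\dim Y<\dim X$ whose general fibres are rationally connected. Our next goal is an analogue of the Margulis lemma.

\begin{prop}\label{prop:small}
For every $n\ge2$ there are $\eps>0$ and $m$ with the following property. Let $X$ be rationally connected of dimension $n$, and let $T\subset\Bir(X)$ be finite and symmetric. Suppose that a big nef class $L$ satisfies $tL\le(1+\eps)L$ for all $t\in T$. Then there is a homomorphism $\langle T\rangle\to\GL_m(\CC)$ whose kernel either preserves a fibration of $X$ or embeds in $\GL_m(\CC)$.
\end{prop}

A \emph{moving family} on a smooth projective variety $W$ is a dominant family of morphisms from smooth projective curves to $W$ whose general member $C$ avoids any given closed subset of codimension at least two. Then $C$ lies in the domain of any given rational map to a projective variety. It defines a linear form $[C]$ on $\mathbf N^1(W)$ which is nonnegative on pseudoeffective classes. The proposition rests on the following lemma.

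\begin{lem}\label{lem:bounded}
Given $d\ge1$ and a rational $\eps\in(0,1)$, there are $\eta,\eps',r>0$ with the following property. Let $W$ be smooth and projective of dimension $d$. Let $B$ be a simple normal crossing $\QQ$-divisor with coefficients in $[0,1-\eps]$, and let $M$ be a nef and big $\QQ$-divisor such that $K_W+B+M$ is pseudoeffective. Consider finitely many moving families such that
\begin{enumerate}
\item[(i)] each of them satisfies $(K_W+B+M)\cdot C<\eta$;
\item[(ii)] for every dominant map $h\colon W\dashrightarrow Y$ with $Y$ smooth, projective and of positive dimension, one of them satisfies $K_Y\cdot h_*C<0$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(a)] $W$ has a $\QQ$-factorial model $V$ such that $(V,B_V+M)$ is $\eps'$-lc and $r$-bounded. Here $B_V$ is the strict transform of $B$ plus $1-\eps$ times the sum of the divisors exceptional over $W$.
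\item[(b)] The forms $[C]$ span a space of dimension at most $r$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $d$. ``Bounded'' means bounded in terms of $d$ and $\eps$. We decrease $\eta$ several times, which does not affect the bounds already obtained.

\emph{Step 1: the threshold.} Let $\tau\le1$ be the least number such that $K_W+\tau(B+M)$ is pseudoeffective. By (ii) with $h=\mathrm{id}$, some $C$ has $K_W\cdot C\le-1$. So (i) gives $\tau\ge1/(1+\eta)$. By~\cite{BCHM10}, $\tau$ is rational and $K_W+\tau(B+M)$ has an ample model $Z$. This divisor is not big, so $\dim Z<d$.

For a model $U$ of $W$, let $\Theta_U$ be the sum of the strict transform of $\tau B$, of $1-\eps$ times the divisors exceptional over $W$, and of the nef part $\tau M$. If $U\to W$ is a log resolution, then $K_U+\Theta_U$ is the pullback of $K_W+\Theta_W$ plus an effective exceptional divisor. The same holds for a morphism between two log resolutions.

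Given a model $Y$ of $Z$, take a log resolution $U$ which maps to $Y$, and run a minimal model program for $K_U+\Theta_U$ over $Y$. We obtain
\[V(Y)\longrightarrow Y^+\longrightarrow Y,\]
where $V(Y)$ is a $\QQ$-factorial minimal model and $Y^+$ is the relative ample model. The second map is birational, and the pair $(V(Y),\Theta_{V(Y)})$ is $\eps$-lc. The first map satisfies the hypotheses of Theorem~\ref{thm:Birkar}, so it defines a $\delta$-lc pair $(Y^+,D+M')$. We take $\delta$ rational.

For two choices of $Y$, the minimal models are crepant to each other over the open set where the two bases agree. Therefore $M'$ does not depend on $Y$. Likewise, the coefficient in $D$ of a prime divisor is the same for all models $Y$ on which that divisor appears.

\emph{Step 2: a bounded base.} If $Z$ is a point, put $Y^\flat=Z$ and go to Step 3. Otherwise choose a smooth model $Y_1$ of $Z$ on which $M'$ descends to a nef divisor, and such that no prime divisor of $W$ is mapped into a subset of codimension at least two of $Y_1$. The second condition is achieved by flattening. Let $Y_2$ be a log resolution of $(Y_1^+,D)$ and of the exceptional locus over $Y_1$. Let $D_2$ agree with $D$ along the divisors of $Y_1$ and have coefficient $1-\delta$ along all other divisors of $Y_2$.

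Then $K_{Y_2}+D_2+M'$ is the pullback of $K_{Y_1^+}+D+M'$ plus an effective divisor exceptional over $Y_1$. In particular it is pseudoeffective. By the choice of $Y_1$, our families map to moving families on $Y_2$ which avoid the divisors exceptional over $Y_1$. Hence
\[(K_{Y_2}+D_2+M')\cdot C=(K_{V(Y_1)}+\Theta_{V(Y_1)})\cdot C\le(K_W+\Theta_W)\cdot C<\eta.\]
Condition (ii) passes to $Y_2$. So, for a small ample $\QQ$-divisor $A$ on $Y_2$, the induction hypothesis applies to $(Y_2,D_2,M'+A)$, with $\delta$ in place of $\eps$. It yields a $\QQ$-factorial bounded $\delta'$-lc pair $(Y^\flat,D^\flat+M'+A)$. The coefficients of $D^\flat$ are those of $D$ along the divisors of $Y_1$, and $1-\delta$ along all other divisors.

\emph{Step 3: a bounded total space.} Put $V=V(Y^\flat)$, and let $\pi\colon Y^+\to Y^\flat$ be the relative ample model. By Step 1, $\pi_*D\le D^\flat$ as divisors. Define $\Sigma$ by
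\[K_{Y^+}+\Sigma+M'+A=\pi^*(K_{Y^\flat}+D^\flat+M'+A),\]
where the nef parts stand for their traces. Since $K_{Y^+}+D+M'$ is $\pi$-ample and $A$ is nef, the negativity lemma gives $\Sigma\ge D\ge0$. By Theorem~\ref{thm:Birkar}(b) for $\pi$, the pair $(Y^+,\Sigma+M'+A)$ is bounded. Hence $K_{Y^+}+D+M'$ has bounded degree. By Theorem~\ref{thm:Birkar}(b) for $V\to Y^+$, the pair $(V,\Theta_V)$ is bounded. When $Z$ is a point, only this last application is needed.

Choose an effective $G\sim_\QQ M$ on $W$, and let $G_V$ be the trace on $V$ of its pullback. The divisor $B_V+G_V$ has bounded degree. The log discrepancies of $(V,B_V+M)$ are at least those of $(V,\Theta_V+(1-\tau)(B_V+G_V))$. As $1-\tau\le\eta$, Theorem~\ref{thm:Birkar}(c) proves (a) for small $\eta$.

\emph{Step 4: the divisors met by the curves.} On a common log resolution $q\colon U\to V$ of $W$ and $V$, write $K_U+\Theta_U=q^*(K_V+\Theta_V)+F$ with $F\ge0$. The first term on the right is pseudoeffective, so $F\cdot C<\eta$ for each of our families. Let $E$ be a prime divisor of $W$ which is exceptional over $V$ and meets one of the $C$. Then $E\cdot C\ge1$, so $E$ has coefficient less than $\eta$ in $F$. Thus
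\[a(E;V,B_V+M)\le a(E;V,\Theta_V)<1+\eta.\]

Let $H'$ be an effective Cartier divisor of bounded degree containing the singular locus of $V$, and put $G'=B_V+G_V+H'$. Then $\ord_EG'\ge1-\eta$. This is clear if the centre of $E$ lies in the singular locus, and otherwise it follows from $a(E;V,0)\ge2$. By Theorem~\ref{thm:Birkar}(c), the pair $(V,B_V+cG'+M)$ is $\eps'/2$-lc for some $c=c(d,\eps)>0$. For small $\eta$, all our divisors $E$ have log discrepancy less than $1$ with respect to it.

By~\cite[Corollary~1.4.3]{BCHM10} there is a $\QQ$-factorial $V'\to V$ extracting exactly these divisors. The crepant boundary on $V'$ is effective, so $V'$ is bounded by Theorem~\ref{thm:Birkar}(b). In particular, its Picard number is bounded. A general member of each family lies in the open set where $W\dashrightarrow V'$ is an isomorphism. Therefore all the forms $[C]$ factor through $N^1(V')_\RR$, which proves (b).
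\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
After a small perturbation, $L$ is an ample $\QQ$-divisor on a smooth model $W_0$, and $tL\le(1+\eps)^2L$. Rescale $L$ so that $K_{W_0}+L$ is pseudoeffective but not big. The $K$-minimal model program with scaling of $L$ ends with a $\QQ$-factorial terminal Mori fibre space $\varphi\colon X'\to Z$, and $K+L$ is numerically trivial on its fibres~\cite{BCHM10}. Theorem~\ref{thm:JLR}, applied to the geometric generic fibre, gives a family of curves $C$ in the fibres of $\varphi$. It is moving on every resolution of $X'$, and
\[L\cdot C=-K\cdot C\le c(n).\]

Let $K_j\subset\CC(X)$ be the intersection of the translates of $\CC(Z)$ by the elements of $T^j$. These fields decrease, and they are algebraically closed in $\CC(X)$. So $K_j=K_{j+1}$ for some $j\le n$, and then $K_j=K_n$ is $T$-invariant.

Suppose $K_n\ne\CC$, and let $X\dashrightarrow Y$ be the corresponding invariant map. Its relative maximal rationally connected quotient contracts the general fibres of every translate of $\varphi$. The function field of this quotient therefore lies in $K_n$. So $X\dashrightarrow Y$ is a fibration in our sense, and the trivial homomorphism does the job.

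Suppose now that $K_n=\CC$. Take $\eta,r$ from Lemma~\ref{lem:bounded} for dimension $n$ and the parameter $1/2$, and fix an integer $R\geq\max(n,r)$. Let $W$ be a smooth model dominating $W_0$ and the translates of $X'$ by $T^R$. We apply the lemma with $B=0$ and $M=L$ to the families $gC$, $g\in T^R$. Since $K_W\cdot gC=K_W\cdot C$, we have
\[(K_W+L)\cdot gC\le\bigl((1+\eps)^{2R}-1\bigr)c(n).\]
This is less than $\eta$ for a suitable $\eps=\eps(n)$, so (i) holds.

To check (ii), let $h\colon W\dashrightarrow Y$ be given. The curves $C$ join general points of the fibres of $\varphi$ and $K_n=\CC$, so some $gC$ is not contracted by $h$. On this curve, $T_W$ is an extension of a trivial bundle by the ample tangent bundle of the fibre. The map $dh\colon T_W\to h^*T_Y$ is generically surjective along the curve and is nonzero on the ample subbundle. Hence $h^*T_Y$ has positive degree on $gC$, as required.

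Thus the span $\mathcal V_j$ of the forms $[gC]$ with $g\in T^j$ has dimension at most $r$ for $j\le R$. So $\mathcal V_j=\mathcal V_{j+1}$ for some $j<R$. This space is a representation of $\langle T\rangle$ of dimension at most $r$. Let $g$ lie in its kernel, so that $g$ fixes $[C]$.

If $\dim Z>0$ and $H$ is ample on $Z$, then $g^*\varphi^*H\cdot C=\varphi^*H\cdot C=0$. So $\varphi\circ g$ contracts the curves $C$, and $g$ preserves the fibration $\varphi$.

If $Z$ is a point, then $X'$ is Fano of Picard number one. The transform under $g$ of a very ample system $|H|$ has the same degree on $C$ as $H$, so it is $\QQ$-linearly equivalent to $H$. Hence $g$ preserves a complete system $|lH|$ and is an automorphism of $X'$. By the boundedness of terminal Fano varieties~\cite{Bir21}, $\Aut(X')$ embeds in $\GL_m(\CC)$ with $m=m(n)$.
\end{proof}

\section{The case of birational transformations}\label{sec:bir}

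\begin{prop}\label{prop:ultra}
Let the $X_i$ be either rationally connected varieties of dimension $n$, or copies of one variety $X$. There is a $J$, depending only on $n$, respectively on $X$, such that every subgroup $\Gamma\subset\prod_\omega\Bir(X_i)$ without $\omega$-free pairs lies in $\cS_J$.
\end{prop}

\begin{proof}
Consider first the rationally connected case. We use induction on $n$. For $n=1$ the assertion follows from Lemma~\ref{lem:linear}. For $n\ge2$ we may assume that $\Gamma$ is finitely generated, and we take $\Gamma_1$ from Proposition~\ref{prop:cones}. It suffices to find $J$, depending only on $n$, such that $\langle T\rangle\in\cS_J$ for all finite symmetric $T\subset[\Gamma_1,\Gamma_1]$.

For almost all $i$, Proposition~\ref{prop:small} applies to $T_i$. We get a homomorphism $\langle T\rangle\to\prod_\omega\GL_m(\CC)$, and Lemma~\ref{lem:linear} applies to its image. The kernel either embeds in $\prod_\omega\GL_m(\CC)$, so that the same lemma applies, or preserves fibrations $X_i\dashrightarrow Y_i$. In the second case it is an extension of a subgroup of $\prod_\omega\Bir(Y_i)$ by a subgroup of $\prod_\omega\Bir(F_i)$, where $F_i$ is the geometric generic fibre. Neither subgroup has $\omega$-free pairs. The varieties $Y_i$ and $F_i$ are rationally connected of smaller dimension, over fields isomorphic to $\CC$. So the induction hypothesis concludes the argument.

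For an arbitrary $X$, let $X\dashrightarrow Z$ be the maximal rationally connected fibration. It is $\Bir(X)$-equivariant, and by the first case it remains to treat $\Bir(Z)$. The variety $Z$ is not uniruled~\cite{GHS03}. By~\cite[\S4]{PS14} it has a $\QQ$-factorial model on which all birational self-maps are isomorphisms in codimension one. So $\Bir(Z)$ acts linearly on the N\'eron--Severi space of this model. The kernel consists of automorphisms fixing an ample class. These form an algebraic group whose neutral component is an abelian variety, because $Z$ is not uniruled. Thus the kernel is virtually abelian, and Lemma~\ref{lem:linear} applies to the image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bir}]
For (a), apply Proposition~\ref{prop:ultra} to the diagonal copy of the subgroup in $\prod_\omega\Bir(X)$.

For (b), let $w$ be a nontrivial two-letter law of the class $\cS_J$. Such a law is obtained from an iterated commutator of $J!$-th powers. If no $N$ works, there are pairs $f_i,g_i$ with $w(f_i,g_i)\ne1$ and with no free pair among the words of length at most $i$. In the rationally connected case they may act on different varieties. The group generated by $f=(f_i)$ and $g=(g_i)$ has no $\omega$-free pair, so it lies in $\cS_J$. Hence $w(f,g)=1$, a contradiction.
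\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AZ}]
If the group has no free pair, it is virtually solvable by Theorem~\ref{thm:bir}(a). Being generated by divisible subgroups, it has no proper subgroup of finite index. So it is solvable, and it is unipotent algebraic by~\cite[Theorem~B]{KZ24}.
\end{proof}

\section{The case of automorphisms}\label{sec:aut}

By Theorem~\ref{thm:bir}(a), every subgroup $\Gamma\subset\Aut(X)$ has a largest virtually solvable normal subgroup $\Rad\Gamma$. The quotient $\Gamma/\Rad\Gamma$ has no nontrivial virtually solvable normal subgroup. Theorem~\ref{thm:main} will follow from Proposition~\ref{prop:ultra} and the next result.

\begin{prop}\label{prop:commute}
Let $X$ be smooth of dimension $n$ with $\chi(X)\ne0$. There is an $R$, depending only on $n$ and $\chi(X)$, with the following property. Let $\Gamma\subset\Aut(X)$ be generated by a finite symmetric set $S$, and let $c\in\Gamma/\Rad\Gamma$. If the conjugates of $c$ by the elements of $S^R$ commute pairwise, then $c=1$.
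\end{prop}

We need a lemma on $p$-adic transformations. Let $p\ge3$, and let $\cO$ be the ring of integers of a finite unramified extension of $\QQ_p$. Let $\mathcal D$ be the group of automorphisms of the Tate algebra $\cO\langle u_1,\dots,u_n\rangle$ that are congruent to the identity modulo $p$.

\begin{lem}\label{lem:padic}
Every subgroup $H\subset\mathcal D$ has a solvable normal subgroup $H_0$ such that
\begin{enumerate}
\item[(a)] $H/H_0$ is torsion-free and has no nontrivial abelian normal subgroup;
\item[(b)] two elements of $H/H_0$ commute if some nonzero powers of them do;
\item[(c)] along an increasing chain of subsets of $H/H_0$, the centralizer decreases strictly at most $2n$ times.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with Lie algebras of analytic vector fields on a polydisc; compare~\cite{ET79}. Let $\mathfrak s$ be such an algebra and $\mathfrak a\ne0$ an abelian ideal, of rank $r$ over the field of meromorphic functions. On a smaller polydisc there are coordinates $(y,v)$ with $\p/\p y_1,\dots,\p/\p y_r\in\mathfrak a$. Then the elements of $\mathfrak a$ have the form $b(v)\p_y$, and those of $\mathfrak s$ have the form
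\[(A(v)y+b(v))\,\p_y+c(v)\,\p_v.\]
If $\mathfrak s$ is solvable, this form, Lie's theorem and induction on $n$ bound its derived length in terms of $n$. So any $\mathfrak s$ has a largest solvable ideal $\mathfrak r$.

Erasing $b$ is a homomorphism into the vector fields on the smaller polydisc, and its kernel is abelian and contains $\mathfrak a$. Apply this with $\mathfrak a$ the last nonzero derived algebra of $\mathfrak r$, and repeat. After finitely many steps we obtain an embedding of $\mathfrak s/\mathfrak r$ into the vector fields on an $n$-dimensional polydisc.

Now consider an increasing chain of sets of vector fields. Choose from them nested bases over the meromorphic functions. A vector field centralizes one of the sets if and only if it commutes with the basis and kills the coefficients of all its elements. The size of the basis increases at most $n$ times, and so does the rank of the differentials of the coefficients. Hence the analogue of (c) holds in $\mathfrak s/\mathfrak r$.

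For $h\in\mathcal D$, the operator $h-1$ has norm at most $1/p$. So $\log h$ is a derivation of norm at most $1/p$, and the Campbell--Hausdorff formula converges; compare~\cite{Poo14,CX18}. Let $\mathfrak s$ be the closed Lie algebra over $\QQ_p$ generated by $\log H$. Its largest solvable ideal $\mathfrak r$ is closed. By the Campbell--Hausdorff formula, $H_0=\{h\in H:\log h\in\mathfrak r\}$ is a solvable normal subgroup, and $\log$ injects $H/H_0$ into $\mathfrak s/\mathfrak r$.

The operator $(e^{\ad\xi}-1)/\ad\xi$ is invertible for $\xi\in\log H$. Therefore two elements of $H/H_0$ commute if and only if their logarithms commute modulo $\mathfrak r$. Together with $\log h^m=m\log h$, this gives (b), (c) and the absence of torsion. Finally, the logarithms of an abelian normal subgroup of $H/H_0$ span an abelian subalgebra of $\mathfrak s/\mathfrak r$. Its closure is stable under each $e^{\ad\log h}$, hence under $\ad\log h$. So it is an ideal, and it must be zero.
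\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:commute}]
Put $G=\Gamma/\Rad\Gamma$. Fix a prime $\ell$, and let $\ell^a$ be the largest power of $\ell$ dividing $\chi(X)$.

\emph{Step 1: reduction modulo $p$.} The variety $X$ and the action of $\Gamma$ spread out to a smooth scheme $\mathcal X$ over a finitely generated domain in which $\ell$ is invertible, with all fibres of Euler characteristic $\chi(X)$. This domain embeds in $\ZZ_p$ for some prime $p\geq3$~\cite[Lemma~3.1]{Bel06}. By the Grothendieck trace formula, a sufficiently divisible power $q$ of $p$ satisfies
\begin{equation}\label{eq:count}
|\mathcal X(\FF_q)|\equiv\chi(X)\pmod{\ell^{a+1}}.
\end{equation}
In particular $\mathcal X(\FF_q)\neq\emptyset$.

Let $\cO$ be the ring of Witt vectors of $\FF_q$. The stabilizer $\Gamma_x$ of a point $x\in\mathcal X(\FF_q)$ acts faithfully on the completed local ring $\cO[[z_1,\dots,z_n]]$. In the coordinates $u=z/p$ it acts on $\cO\langle u\rangle$, by affine maps modulo $p$. So the kernel $H_x$ of $\Gamma_x\to\Aff_n(\FF_q)$ embeds in $\mathcal D$, and it has finite index in $\Gamma$.

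Let $H_0\subset H_x$ be as in Lemma~\ref{lem:padic}. We claim that $H_0=H_x\cap\Rad\Gamma$. The inclusion $\supset$ follows from (a). Conversely, let $H$ be the normal core of $H_x$ in $\Gamma$. The finitely many conjugates of $H_0\cap H$ are solvable and normal in $H$, so they lie in $\Rad\Gamma$. Hence the image of $H_0$ in $G$ centralizes the image $G^0$ of $H$. The centralizer of $G^0$ is normal and virtually abelian, so it is trivial. This proves the claim. Thus, for every $x$, the image of $H_x$ in $G$ satisfies (a)--(c).

\emph{Step 2: $c$ has finite order.} For $j\le R$, let $A_j$ be the abelian group generated by the conjugates of $c$ by $S^j$. Let $C_j$ be the centralizer of $A_j\cap G^0$ in $G^0$. The groups $s(A_j\cap G^0)s^{-1}$, $s\in S$, generate a subgroup of finite index in $A_{j+1}$. So (b) gives
\[C_{j+1}=\bigcap_{s\in S}sC_js^{-1}.\]
If $R>2n$, then $C_j=C_{j+1}$ for some $j<R$ by (c), and so $C_j$ is normal in $G$. Its centre is therefore trivial. But this centre contains $A_j\cap G^0$. Hence $c$ has finite order.

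\emph{Step 3: $c$ is trivial.} If $c\ne1$, replace it by a power of prime order, and repeat Step 1 with $\ell$ equal to that prime. The group $A_R$ is now an elementary abelian $\ell$-group. Its preimage in $\Gamma$ acts on $\mathcal X(\FF_q)$. Let $\Gamma'$ be the preimage of a Sylow $\ell$-subgroup of the resulting permutation group. Its index is prime to $\ell$, so $\Gamma'$ still maps onto $A_R$.

By~\eqref{eq:count}, some point $x$ has a $\Gamma'$-orbit of size at most $\ell^a$. The image $A'$ of $\Gamma'_x$ in $A_R$ then has index at most $\ell^a$. The image of $H_x$ in $G$ is torsion-free, so $A'$ is a subquotient of $\Aff_n(\FF_q)$. As $\ell\ne p$, an $\ell$-subgroup of $\Aff_n(\FF_q)$ is isomorphic to a monomial subgroup of $\GL_n(\CC)$, and so is generated by $2n$ elements. Hence $A_R$ has rank at most $2n+a$.

Take $R>2n+\log_2|\chi(X)|$. Then $A_j=A_{j+1}$ for some $j<R$, and $A_j$ is a nontrivial finite normal subgroup of $G$. This is impossible.
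\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that no $N$ works. Then there are finite symmetric sets $S_i\subset\Aut(X_i)$ such that $\Gamma_i=\langle S_i\rangle$ is not virtually solvable and $S_i^i$ contains no free pair. Here either $X_i=X$, or the $X_i$ are smooth and rationally connected with the same dimension and the same nonzero Euler characteristic. The groups $G_i=\Gamma_i/\Rad\Gamma_i$ are infinite.

The group $\bigcup_{j\ge1}\prod_\omega S_i^j$ has no $\omega$-free pair, so it is virtually solvable by Proposition~\ref{prop:ultra}. Its image $G$ in $\prod_\omega G_i$ is infinite, because the image of $S_i^j$ in $G_i$ has more than $j$ elements. Hence $G$ has a nontrivial abelian normal subgroup. Let $c=(c_i)\ne1$ lie in this subgroup, and take $R$ from Proposition~\ref{prop:commute}. By \L o\'s's theorem, for almost all $i$ we have $c_i\ne1$ and the conjugates of $c_i$ by $S_i^R$ commute pairwise. This contradicts Proposition~\ref{prop:commute}.
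\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:amen}]
Let $a,b\in S^N$ be a free pair. The graph they define on $\Gamma$ is a $4$-regular forest, so at least $2|A|$ edges leave $A$. Thus $|gA\setminus A|\ge|A|/2$ for some $g\in\{a^{\pm1},b^{\pm1}\}$. Writing $g$ as a product of $N$ elements of $S$, we find $s\in S$ with $|sA\setminus A|\ge|A|/(2N)$. So we may take $c=1/(2N)$.
\end{proof}

\end{document}
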